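# The next-to-top term of knot Floer homology: a proof of Sivek's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the knot Floer homology of a null-homologous knot of genus $g\ge1$, in any closed oriented 3-manifold, has at least as large a dimension in Alexander grading $g-1$ as in grading $g$. This proves a conjecture of Sivek and answers a question of Baldwin and Vela-Vick. The inequality respects the Maslov and $\mathrm{Spin}^c$ gradings, and it improves by a factor of $\ell$ for $\ell$-component links. We also show that $HFK^-$ of every nontrivial knot in $S^3$ has a summand $\mathbb F_2[U]/(U)$.

## 1. Introduction

Baldwin and Vela-Vick [BV] asked whether $\widehat{HFK}(K,g-1)\neq0$ for every knot $K\subset S^3$ of genus $g\geq1$. In the same paper, Sivek asked whether

$$\dim\widehat{HFK}(K,g-1)\ \ge\ \dim\widehat{HFK}(K,g).\tag{1}$$

This is now called Sivek's conjecture. It is stated for null-homologous knots in arbitrary 3-manifolds in [BW].

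### Previous results

Inequality (1) was known for:

- thin knots (see [Pe]) and L-space knots (Hedden–Watson [HW]);
- fibered knots in any closed oriented 3-manifold (Baldwin–Vela-Vick [BV]);
- knots in generalized L-spaces with $b_1\le1$ whose top group lies in a single mod 2 Maslov grading, over $\mathbb Q$ (Ni [Ni2]);
- closures of 3-braids (Chen; see [Zh, §1]);
- knots with "$w$-avoiding exterior" (Binns–Wan [BW], August 2026);
- knots in $S^3$ of oriented or unoriented torsion order one (Zhu [Zh], November 2026).

For nontrivial fibered $\ell$-component links in rational homology spheres, Binns and Dey [BD, Theorem 4.1] showed that the next-to-top group has dimension at least $\ell$. For general knots in $S^3$, even nonvanishing was open.

### New results

Let $L=L_1\cup\dots\cup L_\ell$ be an oriented link in a closed, connected, oriented 3-manifold $Y$. Let $F$ be a Seifert surface for $L$, possibly disconnected, with no closed components. Put
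$$g=\tfrac12(\ell-\chi(F)).$$

The group $\widehat{HFL}(Y,L)$ splits over relative $\mathrm{Spin}^c$ structures $\xi$. These form a torsor over $H_1(Y\setminus L)$, and we write $\mu_i$ for the class of the meridian of $L_i$. The surface $F$ defines the symmetrized Alexander grading $A(\xi)$, with $A(\xi+\gamma)=A(\xi)+\gamma\cdot F$. Write $\widehat{HFK}(Y,L,a)$ for the sum of the groups with $A(\xi)=a$. The Maslov grading is understood as a relative cyclic grading when the underlying $\mathrm{Spin}^c$ structure on $Y$ is not torsion.

**Theorem A.** *Use coefficients in $\mathbb F_2$ or $\mathbb Q$, and suppose no component of $F$ is a disk. For every $\xi$ with $A(\xi)=g-1$ and every Maslov grading $d$,*
$$\dim\widehat{HFL}_d(Y,L,\xi)\ \ge\ \sum_{i=1}^{\ell}\dim\widehat{HFL}_{d+1}(Y,L,\xi+\mu_i).$$
*Summing over $d$ and $\xi$ gives*
$$\dim\widehat{HFK}(Y,L,g-1)\ \ge\ \ell\cdot\dim\widehat{HFK}(Y,L,g).$$

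The case $\ell=1$ is Sivek's conjecture in every closed oriented 3-manifold. The top group of a knot in $S^3$ is nonzero [OS2], so the Baldwin–Vela-Vick question also has a positive answer. Equality holds for the torus knots and links $T_{2,k}$, $k\ge2$.

For a knot, write the differential of the knot Floer complex over $\mathbb F_2[U,V]$ as $\partial_0+U\partial_w+V\partial_z+\cdots$. Then $\partial_w$ and $\partial_z$ induce maps on $\widehat{HFK}$ of Alexander degrees $+1$ and $-1$. They record the horizontal and vertical arrows of length one.

**Theorem B.** *Let $K$ be a null-homologous knot of genus $g\ge1$ in a rational homology sphere $Y$, and use $\mathbb F_2$ coefficients. Every class in $\widehat{HFK}(Y,K,g)$ that is killed by $\partial_z$ lies in the image of $\partial_w$. Consequently, $HFK^-(Y,K)$ has at least $\dim\widehat{HFK}(Y,K,g)$ direct summands $\mathbb F_2[U]/(U)$.*

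Special cases of Theorem B are implicit in [HW, BV, Ni2]. Some hypothesis on $Y$ is needed, since both maps vanish for the Borromean knot in $\#^2(S^1\times S^2)$.

**Corollary C.** *If the knot Floer homology or the reduced Khovanov homology of a knot $K\subset S^3$ has dimension at most $7$ over $\mathbb Q$, then $K$ is fibered, or is $5_2$ or its mirror.*

### The method

The strategy resembles Baldwin and Sivek's construction of a contact invariant in sutured monopole homology [BS1]. They close up a sutured manifold using a product piece that carries a chosen arc configuration, and they put a local system on the closing surface. The class contributed by the product model vanishes with constant coefficients, but is a unit with twisted coefficients [BS1, §3.4].

We close up the sutured complement of $F$ by gluing back a product piece, with an arc configuration coming from a branched cover $F\to D^2$. The basepoint maps go from the top Alexander grading to the next one and back. Their composite is homotopic to an explicit matrix $T$ determined by the product piece. For a knot, working mod 2, one can arrange that
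$$T=\begin{pmatrix}1&X'\\ X&X'X\end{pmatrix},$$
where $X,X'$ are holonomies of a local system on $F$. This matrix is invertible exactly when $X'X-XX'$ is. So a *nonabelian* local system can make $T$ a unit, and semicontinuity of rank then gives the inequality for constant coefficients.

Several other ingredients have precedents. Ni [Ni2] studied the composite $\partial_w\partial_z$ using two intersecting curves on $F$. Relations between basepoint maps appear in [Sa, Ze], and Heegaard surfaces containing a given surface appear in [Ju2]. Reading multiplicities along arcs as moving strands is an idea from bordered Floer homology [LOT], where Auroux [Au] used arcs coming from branched covers.

## 2. Background

Let $(\Sigma,\boldsymbol\alpha,\boldsymbol\beta,\mathbf w,\mathbf z)$ be a multi-pointed Heegaard diagram for $(Y,L)$. Suppose it has $n_i$ basepoints of each kind on $L_i$, and put $n=\sum n_i$. Each component of $\Sigma\setminus\boldsymbol\alpha$, and each component of $\Sigma\setminus\boldsymbol\beta$, contains one $z$ and one $w$.

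For $\phi\in\pi_2(x,y)$, let $D(\phi)$ be its domain and $n_p(\phi)$ its multiplicity at a point $p$. For a set of points $S$, let $n_S(\phi)$ be the sum of the multiplicities. We write $\phi\ge0$ if $D(\phi)\geq0$.

Call the diagram *admissible* if the only nonnegative periodic domain with $n_{\mathbf w}=0$ is zero. In an admissible diagram there are finitely many nonnegative classes with given endpoints and basepoint multiplicities.

If $\operatorname{ind}\phi=1$, let $\#\phi$ be the count of holomorphic representatives modulo translation. It vanishes unless $\phi\ge0$. Over $\mathbb Q$ we use coherent orientations [AE, AM]; the choice will not matter. Let $\widetilde C$ be the complex whose differential counts classes missing all basepoints.

We use four standard facts.

**(F1) Gradings** [OS1, OS3]. For $\phi\in\pi_2(x,y)$,
$$M(x)-M(y)=\operatorname{ind}\phi-2n_{\mathbf w}(\phi),\qquad \xi(x)-\xi(y)=\sum_i\big(n_{\mathbf z\cap L_i}(\phi)-n_{\mathbf w\cap L_i}(\phi)\big)\mu_i .$$
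For arbitrary generators, $\xi(x)-\xi(y)$ is represented by a 1-cycle $\gamma(x,y)$ made of paths in $\boldsymbol\alpha$ and in $\boldsymbol\beta$ joining $x$ and $y$. When $\phi$ exists, one can take $\gamma(x,y)=\partial D(\phi)$.

**(F2) Extra basepoints** [OS3, MOS, Ze]. There is a graded isomorphism
$$H_*(\widetilde C)\cong\widehat{HFL}(Y,L)\otimes\bigotimes_iW_i^{\otimes(n_i-1)},$$
where $W_i$ has two generators, in $(M,\xi)$-degrees $(0,0)$ and $(-1,-\mu_i)$.

For a knot with $n=2$, count all index one classes mod 2 with weight $U^{n_{\mathbf w}}V^{n_{\mathbf z}}$. The result is graded homotopy equivalent to the knot Floer complex over $\mathbb F_2[U,V]$ tensored with $W_1$. This is the quasi-stabilization formula of [Ze], with all $U$ variables identified and all $V$ variables identified.

**(F3) Symmetry** [OS1, OS3]. Over $\mathbb F_2$, the groups $\widehat{HFK}(Y,L,\pm a)$ are isomorphic. For a knot, this symmetry exchanges $\partial_z$ and $\partial_w$.

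**(F4) Index two classes** [OS3, Theorem 5.5 and §6]. Suppose $n\ge2$ and no component of $\Sigma\setminus\boldsymbol\alpha$ is also a component of $\Sigma\setminus\boldsymbol\beta$. For $\phi\in\pi_2(x,y)$ of index two, put
$$\kappa(\phi)=\sum_{\substack{\phi=\phi_1*\phi_2\\ \operatorname{ind}\phi_1=\operatorname{ind}\phi_2=1}}\#\phi_1\cdot\#\phi_2 .$$
Then $\kappa(\phi)=0$, unless $x=y$ and $D(\phi)$ is a component of $\Sigma\setminus\boldsymbol\alpha$ or of $\Sigma\setminus\boldsymbol\beta$. In that case $\kappa(\phi)$ is odd.

This is the usual count of the ends of a one-dimensional moduli space. The exceptional ends are boundary degenerations.

## 3. A Heegaard diagram adapted to $F$

From now on $F$ has no disk components. We assume $\widehat{HFK}(Y,L,g)\neq0$, since otherwise Theorems A and B are trivial.

### 3.1 The arc configuration

Choose a branched covering $f:F\to D^2\subset\mathbb C$ with real branch values $-1<t_1<\dots<t_m<1$. We require that exactly one ramification point $c_i$ lies over $t_i$, and that it has order two.

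Such coverings exist. For a connected surface of genus $h$ with $b$ boundary components, take $b+1$ sheets. Use the transposition $(1\,2)$ at the first $2h+1$ branch values, followed by two consecutive copies of each of $(1\,3),\dots,(1\ \,b+1)$. For disconnected $F$, take a disjoint union of these coverings, with distinct branch values.

If $n$ is the degree of $f$, then $n\ge2$ and
$$m=n-\chi(F)=2g+n-\ell.\tag{2}$$
For a knot, $n=2$ and $m=2g+1$.

Put $\mathbf z=f^{-1}(-1)$ and $\mathbf w=f^{-1}(1)$. These points divide $\partial F$ into $n$ *upper arcs* and $n$ *lower arcs*, lying over the two semicircles. Direct each such arc $\lambda$ from its endpoint $z_\lambda\in\mathbf z$ to its endpoint $w_\lambda\in\mathbf w$.

Consider the vertical segment from $t_i$ down to $\partial D^2$. Let $a_i$ be the component of its preimage that contains $c_i$. This is a properly embedded arc with both ends on lower arcs. Define $b_i$ in the same way, using the upward segment.

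The arcs $a_i$ cut $F$ into $n$ disks, each containing exactly one upper arc. Indeed, the complement of the downward segments in $D^2$ is simply connected, so its preimage consists of $n$ sheets. Each unramified lift of a segment has the same sheet on both sides. Likewise, the $b_i$ cut $F$ into $n$ disks, each containing exactly one lower arc.

Let
$$\Gamma=f^{-1}([-1,1]).$$
This is a graph with vertex set $\mathbf z\cup\{c_1,\dots,c_m\}\cup\mathbf w$. Direct its edges from left to right. Then **$\Gamma$ has no directed cycles**.

Vertical projection of $D^2$ onto $[-1,1]$ lifts to a deformation retraction $r:F\to\Gamma$. It takes each upper or lower arc $\lambda$ to a directed path $p_\lambda$ from $z_\lambda$ to $w_\lambda$.

The endpoints of the $a_i$ cut the lower arcs into segments, and $r$ matches these segments bijectively with the edges of $\Gamma$. Write $e^-$ for the segment corresponding to an edge $e$. Define segments $e^+$ of the upper arcs similarly, using the $b_i$.

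### 3.2 The diagram

Cutting $Y$ along $F$ gives a connected balanced sutured manifold with suture $L$. Choose an admissible sutured Heegaard diagram $(G,\boldsymbol\alpha^0,\boldsymbol\beta^0)$ for it [Ju1], with $\partial G=L$. Then
$$\Sigma=F\cup_LG$$
splits $Y$ into handlebodies $U_\alpha$ and $U_\beta$. Each is obtained from a one-sided collar $F\times I$, pinched along $\partial F$, by attaching 1-handles. The belt circles of these handles are $\boldsymbol\alpha^0$ and $\boldsymbol\beta^0$, respectively.

We may assume that the feet of the handles miss the disks $a_i\times I\subset U_\alpha$ and $b_i\times I\subset U_\beta$. Let $\alpha_i$ and $\beta_i$ be the boundaries of these disks. Set
$$\boldsymbol\alpha=\boldsymbol\alpha^0\cup\{\alpha_1,\dots,\alpha_m\},\qquad\boldsymbol\beta=\boldsymbol\beta^0\cup\{\beta_1,\dots,\beta_m\},$$
perturbed inside $G$ to be transverse. Thus $\alpha_i\cap F=a_i$ and $\beta_i\cap F=b_i$, and no other curves meet $F$.

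The $\alpha$-disks cut $U_\alpha$ into $n$ balls, each with exactly one upper arc in its boundary. The same holds for $U_\beta$ and the lower arcs. So $(\Sigma,\boldsymbol\alpha,\boldsymbol\beta,\mathbf w,\mathbf z)$ is a diagram for $L$: push the upper arcs into $U_\alpha$ and the lower arcs into $U_\beta$. We take $f$ to be orientation-preserving everywhere or orientation-reversing everywhere, whichever makes the diagram induce the given orientation of $L$.

For an upper arc $\lambda$, let $D_\lambda$ be the component of $\Sigma\setminus\boldsymbol\alpha$ containing it. For a lower arc $\lambda$, let $D_\lambda$ be the component of $\Sigma\setminus\boldsymbol\beta$ containing it. The only basepoints in $D_\lambda$ are $z_\lambda$ and $w_\lambda$.

### 3.3 Flows

The interior of each segment $e^-$ misses $\boldsymbol\alpha\cup\boldsymbol\beta$. Define the *flow* of a domain $D$ to be the 1-chain on $\Gamma$ whose coefficient on $e$ is the multiplicity of $D$ along $e^-$. The *divergence* of a 1-chain at a vertex is the sum of its outgoing coefficients minus the sum of its incoming coefficients.

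**Lemma 1.** *The flow of $D_\lambda$ is $p_\lambda$. The $2n$ domains $D_\lambda$ are distinct, so (F4) applies.*

*Proof.* If $\lambda$ is a lower arc, then $D_\lambda$ contains $\lambda$ and misses the other lower arcs.

Suppose $\lambda$ is an upper arc. For each edge $e$, a lift of a generic vertical chord joins $e^-$ to $e^+$ without meeting $\boldsymbol\alpha$. So the interior of $e^-$ lies in $D_\lambda$ exactly when $e^+\subset\lambda$. This proves the first claim.

If an upper arc and a lower arc had the same domain, they would have the same path. They would then form a component of $\partial F$ that is null-homotopic in $F$. This is impossible, because $F$ has no disk components. ∎

**Lemma 2.** *There are functions $\sigma_1,\dots,\sigma_m$ from the set of generators to $\{0,1\}$ such that the flow of any $\phi\in\pi_2(x,y)$ has divergence*
$$n_z(\phi)\ \text{ at }z\in\mathbf z,\qquad\sigma_i(x)-\sigma_i(y)\ \text{ at }c_i,\qquad-n_w(\phi)\ \text{ at }w\in\mathbf w .$$
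*The function $N=\sum_i\sigma_i$ satisfies*
$$N(y)-N(x)=n_{\mathbf z}(\phi)-n_{\mathbf w}(\phi).\tag{3}$$
*Moreover, $A+N$ takes the same value on all generators.*

*Proof.* The divergences at the basepoints are immediate from the definition.

The divergence at $c_i$ is the sum of the jumps of $D(\phi)$ along the lower arcs at the two endpoints of $a_i$. The directions of the lower arcs either all agree or all disagree with the boundary orientation of $F\subset\Sigma$. So, up to one overall sign, this sum is the intersection number of $\partial F$ with the part of $\partial D(\phi)$ lying on $\alpha_i$.

That part is a 1-chain joining the $\alpha_i$-coordinates of $x$ and $y$. Let $\delta_i(x)$ be $1$ if the $\alpha_i$-coordinate of $x$ lies in $F$, and $0$ otherwise. The divergence at $c_i$ is therefore $\pm(\delta_i(x)-\delta_i(y))$, with a sign independent of $i$ and $\phi$. Take $\sigma_i=\delta_i$ if the sign is positive, and $\sigma_i=1-\delta_i$ if it is negative. The divergences sum to zero, which gives (3).

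For the last claim, push $F$ into $U_\alpha$, keeping the lower arcs fixed, and extend it slightly across the lower arcs into $U_\beta$. This copy of the Seifert surface meets $\Sigma$ exactly in the lower arcs. By (F1), $A(x)-A(y)$ is the intersection number of $\gamma(x,y)$ with the lower arcs, signed so that it equals $n_{\mathbf z}(D)-n_{\mathbf w}(D)$ on a boundary $\partial D$. The computation above applies equally to the cycle $\gamma(x,y)$. It evaluates this number as $N(y)-N(x)$. ∎

**Lemma 3.** *The diagram is admissible, and $A=g-N$.*

*Proof.* Let $D\ge0$ be a periodic domain with $n_{\mathbf w}(D)=0$. Its flow is nonnegative, has divergence zero at each $c_i$, and vanishes on the edges entering $\mathbf w$. Since $\Gamma$ has no directed cycles, the flow is zero. Thus $D$ vanishes along the lower arcs. The same argument, using the segments $e^+$ and the curves $\beta_i$, shows that $D$ vanishes along the upper arcs.

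Each of $\alpha_1,\dots,\alpha_m,\beta_1,\dots,\beta_m$ crosses $\partial F$, so none of them occurs in $\partial D$. Hence $D$ vanishes on $F$ and is a periodic domain of the sutured diagram $(G,\boldsymbol\alpha^0,\boldsymbol\beta^0)$. That diagram is admissible, so $D=0$.

We assumed $\widehat{HFK}(Y,L,g)\ne0$, and by universal coefficients this holds over $\mathbb F_2$. By (F2) and (F3), $\widetilde C$ has generators in Alexander gradings $g$ and $-g-(n-\ell)$. By (2), these gradings differ by $m$. Since $A+N$ is constant and $0\le N\le m$, the constant is $g$. ∎

Let $C_0$ and $C_1$ be the summands of $\widetilde C$ with $N=0$ and $N=1$. They lie in Alexander gradings $g$ and $g-1$. Lemma 3 and (F2) also show that $\widehat{HFL}(Y,L)$ vanishes in Alexander gradings above $g$.

## 4. Noncommutative coefficients in the top two gradings

Addition of domains is commutative, so one cannot usually weight domains by noncommuting matrices. It is possible in the top two gradings, because there the relevant flows are single directed paths.

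A *state* is a pair $s=(x,v)$, with $x$ a generator and $v$ a vertex of $\Gamma$, of one of three types:

- type $z$: $N(x)=0$ and $v\in\mathbf z$;
- type $c$: $N(x)=1$ and $v$ is the unique $c_i$ with $\sigma_i(x)=1$;
- type $w$: $N(x)=0$ and $v\in\mathbf w$.

An *arrow* $(x,v)\to(y,v')$ is a class $\phi\in\pi_2(x,y)$ with $\phi\ge0$ such that, for all $z\in\mathbf z$ and $w\in\mathbf w$,
$$n_z(\phi)=[v=z]-[v'=z],\qquad n_w(\phi)=[v'=w]-[v=w].\tag{4}$$
Here a bracket equals $1$ if the statement inside is true, and $0$ otherwise. The source and target states are part of the data of an arrow.

Since multiplicities are nonnegative, only the following arrows occur.

| source and target vertices | basepoints covered, each once |
|---|---|
| $z\to$ the same $z$; $\ c_i\to c_j$; $\ w\to$ the same $w$ | none |
| $z\to c_j$ | $z$ |
| $c_i\to w$ | $w$ |
| $z\to w$ | $z$ and $w$ |

**Lemma 4.**

1. *The flow of an arrow $\phi:(x,v)\to(y,v')$ is a directed path $p(\phi)$ from $v$ to $v'$. The path is constant if $v=v'$.*
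2. *If $\phi_1:s\to s'$ and $\phi_2:s'\to s''$ are arrows, so is $\phi_1*\phi_2:s\to s''$. Its path is $p(\phi_1)$ followed by $p(\phi_2)$.*
3. *Suppose $\phi:s\to s''$ is an arrow and $\phi=\phi_1*\phi_2$ with $\phi_1,\phi_2\ge0$. Then there is a unique state $s'$ such that $\phi_1:s\to s'$ and $\phi_2:s'\to s''$ are arrows.*

*Proof.* (1) By Lemma 2 and (4), the flow has divergence $[u=v]-[u=v']$ at every vertex $u$. A nonnegative integral 1-chain with this divergence is the sum of a directed path from $v$ to $v'$ and some directed cycles. The graph $\Gamma$ has no directed cycles.

(2) Flows and the conditions (4) are additive. A directed path in $\Gamma$ is determined by its initial vertex and its set of edges.

(3) Write $s=(x,v)$, and let $y$ be the intermediate generator. We compute $N(y)$ from (3).

- If $\phi_1$ covers no basepoint, then $N(y)=N(x)$. Take $s'$ of the same type as $s$, with the same vertex if $v$ is a basepoint.
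- If $\phi_1$ covers a point of $\mathbf z$ and no point of $\mathbf w$, then $s$ has type $z$ and $N(y)=1$. Take the state of type $c$ at $y$.
- If $\phi_1$ covers $w\in\mathbf w$, then $s$ has type $c$ or type $z$. In the latter case $\phi_1$ must also cover $v$, since otherwise $N(y)=-1$. In both cases $N(y)=0$. Take $s'=(y,w)$.

In each case this is the only choice for which $\phi_1$ satisfies (4). Then $\phi_2$ satisfies (4) by subtraction. ∎

Let $R$ be a commutative algebra over the coefficient field, and let $E$ be a free $R$-module of finite rank. A *weight* assigns an endomorphism $\rho(\phi)$ of $E$ to each arrow, in such a way that
$$\rho(\phi_1*\phi_2)=\rho(\phi_2)\rho(\phi_1)$$
for composable arrows.

Take one copy of $E$ for each state, and group the copies by type:
$$\bigoplus_sE\cdot s=\mathcal Z\oplus\mathcal C\oplus\mathcal W .$$
Given a weight, define an endomorphism of this module by the finite sum
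$$\mathcal D(u\cdot s)=\sum_{\substack{\phi:s\to s'\\ \operatorname{ind}\phi=1}}\#\phi\ \rho(\phi)u\cdot s' .$$
By the table, $\mathcal D$ is triangular. Write $\partial$ for each of its diagonal blocks. Call the other blocks $\Psi:\mathcal Z\to\mathcal C$, $\Phi:\mathcal C\to\mathcal W$ and $J:\mathcal Z\to\mathcal W$.

For a generator $x$ with $N(x)=0$ and an upper or lower arc $\lambda$, let $\phi_{x,\lambda}\in\pi_2(x,x)$ be the index two class with domain $D_\lambda$. It is an arrow $(x,z_\lambda)\to(x,w_\lambda)$, and its path is $p_\lambda$ by Lemma 1. Define $T:\mathcal Z\to\mathcal W$ by
$$T\big(u\cdot(x,z)\big)=\sum_{\lambda:\,z_\lambda=z}\kappa(\phi_{x,\lambda})\,\rho(\phi_{x,\lambda})u\cdot(x,w_\lambda).\tag{5}$$
The sum has two terms, and both coefficients $\kappa$ are odd.

**Proposition 5.** *For every weight,*
$$\partial^2=0,\qquad\partial\Psi+\Psi\partial=0,\qquad\partial\Phi+\Phi\partial=0,\qquad\Phi\Psi+\partial J+J\partial=T .$$

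*Proof.* By parts (2) and (3) of Lemma 4 and the definition of a weight,
$$\mathcal D^2(u\cdot s)=\sum_{\substack{\phi:s\to s''\\ \operatorname{ind}\phi=2}}\kappa(\phi)\,\rho(\phi)u\cdot s''.$$
By (F4), a term can be nonzero only if $\phi$ joins a generator to itself and has domain $D_\lambda$ for some $\lambda$. Such a class covers one $z$ and one $w$. By the table, the arrows of this kind are exactly the $\phi_{x,\lambda}$. So $\mathcal D^2$ equals $T$ on $\mathcal Z$ and vanishes on $\mathcal C\oplus\mathcal W$. The four identities are the blocks of this equation. ∎

## 5. Proof of Theorem A

Let $k$ be the algebraic closure of the coefficient field. Extending scalars to $k$ changes no dimensions, and odd integers are nonzero in $k$. Take $R=k[t,t^{-1}]$ and $E=R^2$.

For each edge $e$ of $\Gamma$, choose a rank one projection $P_e$ of $k^2$. Since $k$ is infinite, we can make all the lines $\operatorname{im}P_e$ and $\ker P_e$ pairwise distinct. Put
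$$X_e=tP_e+t^{-1}(1-P_e)\in SL_2(R).$$
For an edge path $p=e_1^{\pm1}\cdots e_q^{\pm1}$, put $X_p=X_{e_q}^{\pm1}\cdots X_{e_1}^{\pm1}$. This defines a local system on $\Gamma\simeq F$ that is trivial at $t=1$. By Lemma 4(2),
$$\rho(\phi)=X_{p(\phi)}$$
is a weight.

**Lemma 6.** *If $p$ is a homotopically nontrivial loop in $\Gamma$, then $X_p$, acting on $k(t)^2$, has no eigenvalue in $k$.*

*Proof.* After conjugating, we may assume that $p$ is cyclically reduced, of length $q\ge1$. Its $j$th letter contributes a factor $t\Pi_j+t^{-1}(1-\Pi_j)$. Here $\Pi_j=P_e$ for the letter $e$, and $\Pi_j=1-P_e$ for the letter $e^{-1}$.

The coefficient of $t^q$ in $\operatorname{tr}X_p$ is $\operatorname{tr}(\Pi_q\cdots\Pi_1)$. Take indices mod $q$. The equality $\operatorname{im}\Pi_j=\ker\Pi_{j+1}$ would force two consecutive letters to be mutually inverse, so it never holds. Hence $\Pi_q\cdots\Pi_1$ has rank one and maps its image isomorphically to itself. Its trace is therefore nonzero, and $\operatorname{tr}X_p\notin k$.

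Since $\det X_p=1$, an eigenvalue $c\in k$ would give $\operatorname{tr}X_p=c+c^{-1}\in k$. ∎

**Lemma 7.** *The map $T$ is an isomorphism over $k(t)$.*

*Proof.* By (5), $T$ is a direct sum of square blocks, one for each generator $x$ with $N(x)=0$ and each component $L_i$. Fix a block.

List the basepoints of $L_i$ in cyclic order as $z_1,w_1,\dots,z_{n_i},w_{n_i}$. Let $\lambda_j$ be the arc from $z_j$ to $w_j$, and let $\lambda_j'$ be the next arc, directed from $z_{j+1}$ to $w_j$. A vector $(u_1,\dots,u_{n_i})$ in the kernel of the block satisfies
$$\kappa_jX_{p_{\lambda_j}}u_j+\kappa_j'X_{p_{\lambda_j'}}u_{j+1}=0\qquad(j\in\mathbb Z/n_i),$$
with $\kappa_j,\kappa_j'\in k^\times$.

Solving successively around $L_i$ gives $u_1=c\,X_{r(L_i)}u_1$ for some $c\in k^\times$. The loop $r(L_i)$ is homotopically nontrivial, because $F$ has no disk components. Lemma 6 gives $u_1=0$, and then every $u_j=0$. ∎

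Work over $k(t)$. By Proposition 5, $T$ is a chain map homotopic to $\Phi\Psi$. By Lemma 7 it induces an isomorphism on homology. Hence
$$\Psi_*:H_*(\mathcal Z\otimes k(t))\longrightarrow H_*(\mathcal C\otimes k(t))\quad\text{is injective.}$$

Arrows between states of type $z$ have constant paths. So $\mathcal Z$ is a direct sum of untwisted complexes $C_0\otimes E$, one for each $z\in\mathbf z$. By (F1), on a copy with $z\in L_i$, the map $\Psi$ sends degree $(d+1,\xi+\mu_i)$ to degree $(d,\xi)$. Therefore, when $A(\xi)=g-1$,
$$2\sum_in_i\dim H_{d+1}(C_0,\xi+\mu_i)\ \le\ \dim_{k(t)}H_d(\mathcal C\otimes k(t),\xi).\tag{6}$$

The graded complex $\mathcal C$ is finitely generated and free over $R$. At $t=1$ it specializes to $C_1\otimes k^2$. The rank of a matrix over $k(t)$ is at least its rank at $t=1$. Applying this to the differentials into and out of degree $(d,\xi)$ gives
$$\dim_{k(t)}H_d(\mathcal C\otimes k(t),\xi)\ \le\ 2\dim H_d(C_1,\xi).\tag{7}$$

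Write $h_d(\xi)=\dim\widehat{HFL}_d(Y,L,\xi)$. These numbers vanish in Alexander gradings above $g$, so (F2) gives
$$\dim H_{d+1}(C_0,\xi+\mu_i)=h_{d+1}(\xi+\mu_i),$$
$$\dim H_d(C_1,\xi)=h_d(\xi)+\sum_i(n_i-1)\,h_{d+1}(\xi+\mu_i).$$
Combining these with (6) and (7), we obtain
$$\sum_in_i\,h_{d+1}(\xi+\mu_i)\ \le\ h_d(\xi)+\sum_i(n_i-1)\,h_{d+1}(\xi+\mu_i).$$
Subtracting the last sum from both sides proves Theorem A. ∎

## 6. Proof of Theorem B

Now $Y$ is a rational homology sphere, $L=K$ is a knot, and the coefficient field is $\mathbb F_2$. We have $n=2$ and $m=2g+1\ge3$.

Write the paths of the two lower arcs as
$$e_0e_1e_2\cdots e_m:\ z_1\to w_1,\qquad e_0'e_1'e_2'\cdots e_m':\ z_2\to w_2 .$$
Near $c_i$, the covering is modeled on $u\mapsto u^2$. In this model the upper and lower half-planes pair the incoming edges with the outgoing edges in opposite ways. So the paths of the two upper arcs alternate:
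$$e_0e_1'e_2\cdots e_m':\ z_1\to w_2,\qquad e_0'e_1e_2'\cdots e_m:\ z_2\to w_1 .$$

**A first-order weight.** Let $\nu_1(\phi)$ and $\nu_2(\phi)$ be the coefficients of $e_1'$ and $e_2'$ in the flow of $\phi$. No directed path traverses $e_2'$ before $e_1'$. Thus composable arrows satisfy
$$\nu_2(\phi_1)\,\nu_1(\phi_2)=0.\tag{8}$$

Consider a closed walk through states, in which arrows may be traversed in either direction. The signed sum of its domains is a periodic domain. By (4), it has multiplicity zero at every basepoint. Since $H_2(Y;\mathbb Z)=0$, it is zero. It follows that there is an integer-valued function $\theta$ on states such that
$$\nu_2(\phi)=\theta(s')-\theta(s)\quad\text{for every arrow }\phi:s\to s'.$$

For an arrow $\phi$ with source $s$, put $\omega(\phi)=\nu_1(\phi)\theta(s)$. For composable arrows starting at $s$, equation (8) gives
$$\omega(\phi_1)+\omega(\phi_2)=\nu_1(\phi_1)\theta(s)+\nu_1(\phi_2)\big(\theta(s)+\nu_2(\phi_1)\big)=\omega(\phi_1*\phi_2).$$
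Take $E=R=\mathbb F_2[\epsilon]/(\epsilon^2)$. Then $\rho(\phi)=1+\epsilon\,\omega(\phi)$ is a weight. It equals $1$ on arrows with constant path, so $\mathcal Z$ and $\mathcal W$ are untwisted.

**The composite.** Fix $x$ with $N(x)=0$. Exactly two of the four paths $p_\lambda$ contain $e_1'$: the lower path from $z_2$ and the upper path from $z_1$. Both end at $w_2$, and only the first contains $e_2'$. Hence $\theta(x,z_1)-\theta(x,z_2)=1$, and
$$\sum_\lambda\rho(\phi_{x,\lambda})=4+\epsilon\big(\theta(x,z_1)+\theta(x,z_2)\big)=\epsilon .\tag{9}$$

Define chain maps $\iota:C_0\otimes R\to\mathcal Z$ and $\pi:\mathcal W\to C_0\otimes R$ by
$$\iota(x)=(x,z_1)+(x,z_2),\qquad\pi(x,w_j)=x .$$
Equations (5) and (9) give $\pi T\iota=\epsilon\cdot\mathrm{id}$. Put $\Psi'=\Psi\iota$ and $\Phi'=\pi\Phi$. By Proposition 5,
$$\Phi'\Psi'\simeq\epsilon\cdot\mathrm{id}\quad\text{on }C_0\otimes R.\tag{10}$$

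Let $\Psi_0:C_0\to C_1$ and $\Phi_0:C_1\to C_0$ be the reductions of $\Psi'$ and $\Phi'$ modulo $\epsilon$. They count the index one classes with $(n_{\mathbf z},n_{\mathbf w})=(1,0)$ and $(0,1)$, respectively. By (F2) we can identify
$$H_*(C_0)=\widehat{HFK}(Y,K,g),\qquad H_*(C_1)=\widehat{HFK}(Y,K,g-1)\oplus\widehat{HFK}(Y,K,g)$$
so that $\Psi_0$ induces $v\mapsto(\partial_zv,0)$ and $\Phi_0$ induces $(v',v)\mapsto\partial_wv'$.

**The inclusion.** Let $v\in C_0$ be a cycle with $\partial_z[v]=0$. Then $\Psi_0v$ is the untwisted boundary of some $u\in C_1$. In the twisted complex $\mathcal C$ we therefore have
$$\Psi'v+\partial u=\epsilon u'\quad\text{for some }u'\in C_1 .$$
The left side is a cycle, so $u'$ is a cycle of the untwisted complex $C_1$.

Apply $\Phi'$ and use (10). We find that $\epsilon(v+\Phi_0u')$ is a boundary in $C_0\otimes R$. This complex is untwisted, so $v+\Phi_0u'$ is a boundary in $C_0$. Thus $[v]=[\Phi_0u']$ lies in the image of $\partial_w$.

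**The summands.** Up to homotopy, the complex computing $HFK^-(Y,K)$ is a sum of copies of $\mathbb F_2[U]$ and of two-step complexes with differential $U^j$, $j\geq1$. The number of summands with $j=1$ is the rank of $\partial_w$ on $\widehat{HFK}(Y,K)$.

Let $q$ be the rank of $\partial_z$ on $\widehat{HFK}(Y,K,g)$. By the inclusion just proved, $\partial_w$ has rank at least $\dim\widehat{HFK}(Y,K,g)-q$ on Alexander grading $g-1$. By (F3), it has rank $q$ on Alexander grading $-g$. These two gradings are distinct, so the total rank is at least $\dim\widehat{HFK}(Y,K,g)$. ∎

## 7. Proof of Corollary C

Use rational coefficients. By Dowlin's theorem [Do], the dimension of reduced Khovanov homology is at least that of $\widehat{HFK}$. So we may assume $\dim\widehat{HFK}(K)\le7$.

Suppose $K$ is not fibered. Then $g\geq1$, and $h=\dim\widehat{HFK}(K,g)$ is at least $2$ by [OS2, Gh, Ni1].

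If $g\ge2$, the four gradings $\pm g$, $\pm(g-1)$ are distinct. Theorem A and symmetry then give $\dim\widehat{HFK}(K)\ge4h\ge8$, a contradiction. So $g=1$. Now Theorem A gives $7\ge3h$, so $h=2$.

Baldwin and Sivek [BS2, Theorem 1.2 and Table 1] classified the genus one knots with $h=2$. Up to mirroring they are $5_2$, $15n_{43522}$, the twisted Whitehead doubles $\mathrm{Wh}^\pm(T_{2,3},2)$, and the pretzel knots $P(-3,3,2j+1)$. All of these except $5_2$ have $\dim\widehat{HFK}=9$. ∎
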